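# Counting guts: relative hyperbolicity of one-relator groups and negatively curved 2-complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Louder and Wilton that a one-relator group of primitivity rank two is hyperbolic relative to its two-generator peripheral subgroup. We also show that all its finitely generated subgroups are relatively quasiconvex. The same argument proves Wilton's conjecture that a finite 2-complex of negative irreducible curvature has a hyperbolic, locally quasiconvex fundamental group. The method adapts the index count of Gabai and Kazez for the guts of a lamination.

## 1. Introduction

Let $F$ be a finitely generated free group, let $w\in F$, and let $G=F/\langle\!\langle w\rangle\!\rangle$. Puder's *primitivity rank* $\pi(w)$ is the least rank of a subgroup of $F$ containing $w$ as a non-primitive element.

Suppose that $\pi(w)=2$. Louder and Wilton [LW1, §6] proved that among the rank-two subgroups in which $w$ is non-primitive there is one, $K$, containing all the others. They also proved that the two-generator one-relator group $P=K/\langle\!\langle w\rangle\!\rangle$ embeds in $G$. They conjectured that $G$ is hyperbolic relative to $P$ [LW1, Conjecture 1.12].

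**Theorem A.** *If $\pi(w)=2$, then $G$ is hyperbolic relative to $P$, and every finitely generated subgroup of $G$ is relatively quasiconvex.*

One-relator groups with $\pi(w)\neq2$ are hyperbolic [N, L1]. Combining this with Theorem A and standard properties of relatively hyperbolic groups [Os, Bu] gives the following.

**Corollary.** *Every finitely generated one-relator group is hyperbolic, or hyperbolic relative to a two-generator one-relator subgroup. If $\pi(w)=2$, then $P$ is malnormal and undistorted in $G$, and $G$ has solvable conjugacy problem if and only if $P$ does.*

Our second theorem allows any number of relators. It proves Conjecture 12.9 of Wilton [W1]. The maximal irreducible curvature $\rho_+$ is recalled in §2.

**Theorem B.** *Let $X$ be a finite connected 2-complex with $\rho_+(X)<0$. Then $\pi_1X$ is hyperbolic and locally quasiconvex. Moreover, there is a constant $C$ such that every subgroup generated by based loops of total length $L\geq1$ is $CL$-quasiconvex.*

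### Previous results

One-relator groups are hyperbolic when $\pi(w)=1$, by Newman [N], and when $\pi(w)\ge3$, by Linton [L1]. Linton also reduced hyperbolicity of a one-relator group to that of certain two-generator subgroups [L2]. In [L3] he proved that $G$ is locally quasiconvex and hyperbolic exactly when $\pi(w)\ne2$, and he proved relative hyperbolicity results for mapping tori of free groups. A recent preprint [OAI] (see also [KM]) states that one-relator groups without Baumslag–Solitar subgroups are hyperbolic. Theorem A has no hypothesis on $P$, so it covers the non-hyperbolic groups as well. Its proof uses none of these results.

For $\rho_+(X)<0$, the group $\pi_1X$ was known to be coherent [LW2; W1, Theorem 12.8]. Hyperbolicity and local quasiconvexity were known for one-relator complexes [L1, L3], and for CAT(0) complexes with convex cells and negative sectional curvature [Wi, MW2]. Ta Shma [TS, §5.3] proved hyperbolicity when negative immersions are certified by his bislim structures. To my knowledge, both conclusions of Theorem B were open in general.

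Theorem B is the branched form of Wise's conjecture on negative immersions [Wi, Conjecture 14.2]. We do not settle the original form, whose hypothesis concerns only unbranched immersions.

### The method

Gabai and Kazez [GK] pull a genuine lamination back to a spanning disk and assign an index to each complementary piece. The indices sum to the Euler characteristic. The $I$-bundle pieces have nonpositive index, interior pieces of the guts have negative index, and positive index occurs only at the boundary. The boundary length therefore bounds the number of times the disk meets the guts.

We make the same count with a minimal immersed 2-complex in place of the disk. For Theorem A, the parts that lift to the presentation complex of $P$ play the role of the $I$-bundle, and the guts are the vertices where two such lifts disagree. For Theorem B every vertex belongs to the guts, so no analogue of Gabai's Ubiquity Theorem is needed.

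We have no lamination to supply an index, so we obtain one from Farkas' lemma. Linear programs of this kind were used by Calegari [Ca], Wilton [W2], and Louder and Wilton [LW2]. To apply them we introduce a mod 2 condition, *tightness*, which minimal complexes satisfy and which survives cutting and regluing.

## 2. Complexes and tightness

Graphs have oriented edges and may have loops and multiple edges. Maps send vertices to vertices and edges to edges. Write $X=(\Omega,S)$, where $\Omega$ is the 1-skeleton and the immersion $S\to\Omega$ of a finite union of circles gives the attaching maps. Products of graphs are fibre products over $\Omega$ unless another base is shown.

A *complex over $X$* is a pair of finite graphs $Y=(\Gamma,\Lambda)$ with maps $\Lambda\to\Gamma\to\Omega$ and $\Lambda\to S\to\Omega$ having the same composite, where $\Lambda\to S$ is locally bijective. The components, edges and vertices of $\Lambda$ are called *faces*, *sides* and *corners*. Let $\operatorname{Area}(Y)$ be the sum of the degrees with which the faces cover components of $S$, and put
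$$\tau(Y)=\chi(\Gamma)+\operatorname{Area}(Y).$$
We also regard $Y$ as a 2-complex, with a disk attached along each face. If all the degrees are one, $Y$ is *unbranched*, and then $\tau(Y)=\chi(Y)$.

The complex $Y$ is *folded* if $\Gamma\to\Omega$ is an immersion and $\Lambda\to\Gamma\times S$ is injective. To *fold* $Y$, fold $\Gamma$ as in [St] and replace $\Lambda$ by its image in $\Gamma\times S$. Folding is surjective on fundamental groups. We call $Y$ *essential* if folding is a homotopy equivalence on $\Gamma$ and is injective on $\Lambda$.

The *link* of a vertex $x$ has a vertex for each half-edge at $x$ and an edge for each corner over $x$. It has no loops. We call $Y$ *visibly irreducible* if every link is connected, has at least two vertices, and has no cut vertex and no vertex of valence one.

Wilton's invariant $\rho_+(X)$ is the supremum of $\tau/\operatorname{Area}$ over the essential irreducible complexes over $X$. These include the essential visibly irreducible ones. We use only the following consequence of $\rho_+(X)<0$.

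> **(N)** Every connected, essential, visibly irreducible complex $Y$ over $X$ has $\tau(Y)<0$.

### Unfolding

We use Whitehead's move in the form found in [W1, LW2]. Suppose that a half-edge $e$ at $x$ is a cut vertex of its component of the link. Partition the other half-edges at $x$ into sets $U_1,U_2$, each joined to $e$ by a corner, with no corner joining $U_1$ to $U_2$. Split $x$ into vertices $x_1,x_2$ carrying $U_1,U_2$. Split the edge of $e$ into two edges, issuing from $x_1$ and $x_2$, with a common far end. Distribute its sides according to their corners at $e$.

The result $Y'=(\Gamma',\Lambda)$ is an *unfolding* of $Y$. The map $\Gamma'\to\Gamma$ is a homotopy equivalence, and any subgraph missing $x$ lifts to $\Gamma'$. Both new edges have sides. Since $\Lambda$ is unchanged, every sequence of unfoldings terminates.

### Tightness

Let $Y$ be connected and let $T$ be the universal cover of $\Gamma$. Then $\widetilde\Lambda=\Lambda\times_\Gamma T$ is a disjoint union of *lines*, each of which embeds in $T$.

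Let $E$ be a set of vertices of $\Gamma$. An *$E$-cycle* is a possibly infinite set $z$ of corners and sides of $\widetilde\Lambda$ such that:

- **(Z1)** a corner not lying over $E$ and its two adjacent sides are either all in $z$ or all outside $z$;
- **(Z2)** every edge of $T$ with an endpoint not lying over $E$ has an even number of sides in $z$.

We say that $Y$ is *tight away from $E$* if every corner of $\widetilde\Lambda$ not lying over $E$ belongs to an $E$-cycle. When $E=\varnothing$ we say simply *cycle* and *tight*. Thus a cycle is a set of lines crossing every edge of $T$ an even number of times.

**Lemma 2.1.** *Let $Y$ be connected.*

1. *If $Y$ is tight and $Y'$ is obtained from $Y$ by unfoldings, then no edge of $Y'$ has exactly one side.*
2. *If $Y$ has a single face, and this face represents a primitive element of $\pi_1\Gamma$, then the only cycle is empty.*

*Proof.* Say that a line *crosses* a clopen set $U\subset\partial T$ if exactly one of its ends lies in $U$. In any cycle, an even number of lines cross $U$. Indeed, this is (Z2) when $U$ is the boundary of a half-tree. Every clopen set is a finite disjoint union of such boundaries, and crossing numbers add mod 2.

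Hence a line that is the only one crossing some clopen set belongs to no cycle. This property of a line is unchanged when $\Gamma$ is replaced by a homotopy equivalent finite graph. For (1), a line through an edge of $Y'$ with one side would have this property. For (2), every line has it, as one sees in the Cayley tree of a basis containing the primitive element. ∎

**Lemma 2.2.** *Let $X'\to X$ be a connected cover, and let $B_0\subset B$ be finite subgraphs of $X'$. Suppose that $B_0$ is connected, that $\pi_1B_0\to\pi_1X'$ is onto, and that each component of $B$ missing $B_0$ contains a loop that is not null-homotopic in $X'$. Let $\mathcal L$ be a finite set of loops in $B$ that are null-homotopic in $X'$.*

*Then the inclusion of $B$ factors as $B\subset Y\to X'$, where $Y$ is connected, folded and unbranched, and:*

1. *$\pi_1B_0\to\pi_1Y$ is onto, and the loops of $\mathcal L$ are null-homotopic in $Y$;*
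2. *every edge outside $B$ has at least two sides;*
3. *$Y$ is tight away from the vertex set $V(B)$.*

*Proof.* Call a factorization *admissible* if $Y$ is connected, unbranched and satisfies (1).

To construct one, enlarge $B$ to a finite connected subgraph $B'$ of $X'$. The group $\pi_1B'$ is generated by $\pi_1B_0$ and finitely many loops that are null-homotopic in $X'$. Write these loops, and those of $\mathcal L$, as products of conjugates of face boundaries. For each factor, attach to $B'$ at the base point an arc with a disk at its end. Then fold. The group $\pi_1B'$ surjects onto the fundamental group of the result. The chosen loops are null-homotopic there, because the folded 1-skeleton is $\pi_1$-injective in the 1-skeleton of $X'$.

Choose an admissible $Y$ with the fewest faces and, subject to that, the fewest edges. It is folded.

Suppose that an edge outside $B$ has no sides. By (1) and van Kampen's theorem it separates $Y$, and the part not containing $B_0$ is simply connected. That part contains no component of $B$, so it can be deleted together with the edge. This contradicts minimality.

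Unfolding at vertices outside $B$ preserves admissibility. So does collapsing a face across an edge outside $B$ that has one side. Hence no such edge exists, either in $Y$ or after such unfoldings. In particular (2) holds.

For (3), unfold at vertices outside $B$ for as long as possible, obtaining $Y'$. At a vertex outside $B$, each component of the link has no cut vertex and has all valences at least two. Any two of its edges therefore lie on an embedded circuit. The universal cover $T'$ of $\Gamma'$ is $\Gamma'\times_\Gamma T$, and it carries the same $\widetilde\Lambda$.

Take a corner not lying over $B$. In the link of its vertex in $T'$, choose an embedded circuit through it. At each half-edge that it visits, this circuit selects two sides. If the far end of that edge does not lie over $B$, these sides end at two adjacent edges of the link there; choose an embedded circuit through those two edges. Continue outwards. Since $T'$ is a tree, the choices never conflict.

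Let $z$ consist of all chosen corners and their adjacent sides. It satisfies (Z1), and each edge of $T'$ has zero or two sides in $z$. Each edge of $T$ therefore has an even number. So $z$ is a $V(B)$-cycle containing the given corner. ∎

## 3. Closed complexes

From now on we treat two cases together, and write $G=\pi_1X$ in both.

**Absolute case.** The complex $X$ satisfies (N).

**Relative case.** The complex $X$ is the presentation complex of $F/\langle\!\langle w\rangle\!\rangle$, where $w$ is cyclically reduced and $\pi(w)=2$. In particular $w$ is not a proper power. Let $Q$ be the image of the based lift of $S$ to the cover of $\Omega$ corresponding to $K$. Since $w$ is neither a proper power nor primitive in $K$, it lies in no proper free factor of $K$. Thus $\pi_1Q=K$, $\chi(Q)=-1$, and $S\to Q$ crosses every edge at least twice. For any complex $Y$ over $X$, the map $S\to Q$ induces a map $\Lambda\to\Gamma\times Q$.

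In the relative case, a *marked complex* $(Y,\Delta)$ is a folded complex $Y$ with a subgraph $\Delta\subset\Gamma\times Q$ disjoint from the image of $\Lambda$. A cell of $\Gamma$ is *marked* if it lies in the image of $\Delta$. A vertex of $\Gamma$ is a *gut vertex* if at least two vertices of $\Delta\cup\operatorname{im}\Lambda\subset\Gamma\times Q$ lie over it.

In the absolute case, a marked complex is a folded complex with $\Delta=\varnothing$, and every vertex is a gut vertex.

In both cases let $g(Y,\Delta)$ be the number of gut vertices, and put
$$\tau(Y,\Delta)=\tau(Y)-\chi(\Delta).$$
Call $(Y,\Delta)$ *closed* if:

- $\Gamma$ is connected and has an edge;
- every unmarked edge has at least two sides;
- either $\Delta\ne\varnothing$ or $Y$ is tight.

**Proposition 3.1.** *If $(Y,\Delta)$ is closed, then $\tau(Y,\Delta)\le0$. Equality implies $g(Y,\Delta)=0$.*

*Proof in the absolute case.* Unfold $Y$ for as long as possible. By Lemma 2.1(1), every edge still has at least two sides. Now split each vertex into one vertex for each component of its link. The resulting components $Y_j=(\Gamma_j,\Lambda_j)$ are visibly irreducible.

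Each map $\Gamma_j\to\Gamma$ is $\pi_1$-injective and factors through the folding of $\Gamma_j$. Also, $\Lambda_j$ injects into $\Gamma\times S$. Hence $Y_j$ is essential. Unfolding preserves $\tau$ and splitting vertices increases it, so (N) gives $\tau(Y)\le\sum_j\tau(Y_j)<0$. ∎

For the relative case we use the dependence theorem of Louder and Wilton. We need it in the form of their pushout inequality for branched maps [LW1, §§2–3], of which [LW1, Corollary 1.17] is the special case of immersions.

**Pushout inequality.** *Let $X=(\Omega,S)$ be a one-relator complex whose relator is not a proper power. Let $Y=(\Gamma,\Lambda)$ be a connected complex over $X$ with $\Lambda\neq\varnothing$. Suppose that every edge has at least two sides and that $\Lambda\to\Gamma\times S$ is injective on edges. If $W$ is the pushout of the graphs $\Gamma\leftarrow\Lambda\to S$, then*
$$\tau(Y)\le\chi(W)+1.$$

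*Proof of Proposition 3.1 in the relative case.* Each component of $\Delta$ immerses in $Q$, so it embeds in a connected finite cover of $Q$ [St]. Let $\widehat Q\supset\Delta$ be the disjoint union of these covers, and let $d$ be its total degree. Define $Y^+=(\Gamma^+,\Lambda^+)$ by
$$\Gamma^+=\Gamma\cup_\Delta\widehat Q,\qquad \widehat\Lambda=\widehat Q\times_QS,\qquad \Lambda^+=\Lambda\sqcup\widehat\Lambda .$$
If $\Delta$ is empty, then $Y^+=Y$. The complex $Y^+$ is connected, and every edge has at least two sides. Since $\chi(\widehat Q)=-d$ and $\widehat\Lambda$ has area $d$, we have $\tau(Y^+)=\tau(Y,\Delta)$.

We check injectivity on edges. Fix edges $e$ of $\Gamma^+$ and $s$ of $S$, and let $q$ be the image of $s$ in $Q$. At most one side of $\Lambda$ lies over $(e,s)$, because $Y$ is folded. A side of $\widehat\Lambda$ over $(e,s)$ has the form $(\hat q,s)$. Here $\hat q=e$ if $e\notin\Gamma$, and $\hat q=(e,q)\in\Delta$ if $e\in\Gamma$, so this side is also unique. Both kinds cannot occur together, because $\Delta$ misses the image of $\Lambda$.

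Let $W$ be the pushout for $Y^+$. Base it at the image of the base point of $S$, and let $J\le F$ be the image of $\pi_1W$. Then $w\in J$. We claim that $w$ is not primitive in $J$.

Suppose first that $\Delta\ne\varnothing$. Let $s,s'$ be cells of $S$ over the same cell of $Q$, and choose a cell $\hat q$ of $\widehat Q$ over that cell. Then $(\hat q,s)$ and $(\hat q,s')$ have the same image in $\Gamma^+$, so $s$ and $s'$ are identified in $W$. Thus $S\to W$ factors through $Q$, and $K\le J$. An element primitive in $J$ is primitive in every subgroup containing it, so the claim follows.

Suppose next that $\Delta=\varnothing$, so that $Y$ has a nonempty cycle. Let $\overline W$ be the folding of $W$, so that $\pi_1\overline W=J$. The immersion $\Gamma\to\overline W$ lifts to an embedding of universal covers. Since $Y$ is folded, this sends distinct lines of $Y$ to distinct lines of the complex $(\overline W,S)$. That complex therefore has a nonempty cycle, and Lemma 2.1(2) proves the claim.

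As $\pi(w)=2$, the rank of $J$ is at least two. Hence
$$\tau(Y,\Delta)\le\chi(W)+1\le 2-\operatorname{rank}J\le0.$$

If $\tau(Y,\Delta)=0$, then $J$ has rank two, so $J\le K$. Thus $W$ lifts to the cover corresponding to $K$. Since $S\to W$ is onto, this lift is a map $W\to Q$ compatible with $S\to Q$. Let $u$ be the composite $\Gamma\to W\to Q$.

Every vertex $(x,q)$ of $\Delta\cup\operatorname{im}\Lambda$ comes from a corner of $\Lambda^+$ lying over $x$ and over some $s\in S$ that maps to $q$. The vertices $x$ and $s$ are identified in $W$, so $q=u(x)$. Hence there are no gut vertices. ∎

## 4. The index count

A *labelled graph* is a finite graph immersed in $\Omega$ whose vertices and edges carry labels from a fixed finite set. The *type* of a vertex records its image in $\Omega$, its label, and the image and edge label of each incident half-edge. There are finitely many types. For a function $f$ on types, write $f(\Gamma)$ for its sum over the vertices of $\Gamma$.

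**Lemma 4.1.** *Let $\mathcal T$ be a set of types, and let $f,g$ be real functions on types, with $g\geq0$. Suppose that every connected labelled graph with all its types in $\mathcal T$ satisfies $f(\Gamma)\le0$, with equality only if $g(\Gamma)=0$. Then there are $\varepsilon,C>0$ such that every labelled graph satisfies*
$$\varepsilon\, g(\Gamma)\le Cb-f(\Gamma),$$
*where $b$ is the number of its vertices with type outside $\mathcal T$.*

*Proof.* Take the real vector space with basis the pairs (edge of $\Omega$, label). For a type $t$, let $\partial t$ be the sum of the pairs given by its initial half-edges, minus the sum of those given by its terminal half-edges. These vectors sum to zero over the vertices of any labelled graph.

Conversely, consider the rational polyhedral cone
$$\Big\{x\in\mathbb R_{\ge0}^{\mathcal T}:\ \sum_t x_t\,\partial t=0\Big\}.$$
Each integer point is realized by a labelled graph: take $x_t$ vertices of type $t$ and pair off matching half-edges. The cone is spanned by finitely many integer points. By the hypothesis, applied to components, each of these satisfies $f<0$ or $f=g=0$. Hence $f+\varepsilon g\le0$ on the cone for some $\varepsilon>0$.

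By Farkas' lemma there is a linear functional $\phi$ with $f(t)+\varepsilon g(t)\le\phi(\partial t)$ for all $t\in\mathcal T$. Define the *index* of any type by
$$I(t)=f(t)-\phi(\partial t).$$
Then $I(\Gamma)=f(\Gamma)$ for every labelled graph. On $\mathcal T$ we have $I\le-\varepsilon g$. On the finitely many other types we have $I\le C-\varepsilon g$ for some $C>0$. Summing over the vertices proves the lemma. ∎

Let $(Y,\Delta)$ be a connected marked complex. A nonempty set $E_0$ of vertices is a *boundary set* if:

- every unmarked edge with an endpoint outside $E_0$ has at least two sides;
- $Y$ is tight away from the set $E$ consisting of $E_0$ and the marked vertices.

**Proposition 4.2.** *There are $\varepsilon,C>0$, depending only on $X$, such that every connected marked complex with a boundary set $E_0$ satisfies*
$$\varepsilon\, g(Y,\Delta)\le C|E_0|-\tau(Y,\Delta).$$

*Proof.* Label each vertex or edge $c$ of $\Gamma$ by a triple $(\Lambda_c,\Delta_c,V_c)$. Here $\Lambda_c$ and $\Delta_c$ are the fibres over $c$, regarded as sets of cells of $S$ and $Q$. The family $V_c$ consists of the subsets of $\Lambda_c$ obtained by restricting $E$-cycles to the fibre over a lift of $c$ to $T$. It does not depend on the lift, since deck transformations preserve $E$-cycles. The labels come from a finite set depending only on $X$.

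Let $\mathcal T$ be the set of all types that occur at a vertex outside $E_0$, as $(Y,\Delta,E_0)$ varies. A vertex $x$ with type in $\mathcal T$ has the following properties, since each can be read from its type.

**(a)** For each half-edge $e$ at $x$, the corresponding endpoints of the elements of $\Lambda_e$ and $\Delta_e$ lie in $\Lambda_x$ and $\Delta_x$. Both sides adjacent to any element of $\Lambda_x$ occur at the corresponding half-edges. The set $\Delta_x$ misses the image of $\Lambda_x$.

**(b)** There is a half-edge at $x$. Every half-edge $e$ at $x$ has $\Delta_e\ne\varnothing$ or $|\Lambda_e|\ge2$.

**(c)** If $\Delta_x=\varnothing$, then the members of $V_x$ cover $\Lambda_x$. In that case, for each half-edge $e$ at $x$, passing from a set of corners to its adjacent sides at $e$ gives a surjection $V_x\to V_e$, and every member of $V_e$ has even size.

Now take any connected labelled graph $\Gamma$ with all types in $\mathcal T$. By (a), its labels define subgraphs $\Lambda\subset\Gamma\times S$ and $\Delta$ that form a marked complex. By (b), there is an edge, and every unmarked edge has at least two sides. If $\Delta=\varnothing$, then (c) lets us extend any member of any $V_x$, one edge at a time, over the universal covering tree. The extension is a cycle, so the complex is tight. Thus the marked complex is closed.

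Let $|S_s|$ be the length of the component of $S$ containing $s$, and put
$$f(x)=1-\tfrac12\operatorname{val}(x)+\sum_{s\in\Lambda_x}\frac1{|S_s|}-|\Delta_x|+\tfrac12\sum_{e\text{ at }x}|\Delta_e|.$$
This depends only on the type of $x$, and it sums to $\tau(Y,\Delta)$. Being a gut vertex also depends only on the type. Proposition 3.1 now supplies the hypothesis of Lemma 4.1, and for the original complex we have $b\le|E_0|$. ∎

## 5. Two estimates in the universal cover

Let $\mathcal C$ be the 1-skeleton of the universal cover $\widetilde X$. We define a 2-complex $Z\supset\mathcal C$ on which $G$ acts.

In the absolute case, $Z=\widetilde X$.

In the relative case, call the components of $\mathcal C\times Q$ *sheets*. They are locally finite graphs. The group $G$ permutes them transitively, and their stabilizers are the conjugates of $P$. Form $Z$ by attaching the cone on each sheet to $\mathcal C$, along the projection. Thus $Z$ has a *cone vertex* for each sheet, a *spoke* for each vertex of $\mathcal C\times Q$, and a triangle for each edge of $\mathcal C\times Q$.

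In both cases the vertices of $\mathcal C$ have finite valence in $Z$, and the faces of $Z$ have perimeter at most some integer $m\ge2$. Distances are measured in the 1-skeleton of $Z$. All chains have coefficients in $\mathbb Z/2$.

Let $H\le G$ be finitely generated and put $X_H=H\backslash\widetilde X$. Let $B_0\subset X_H$ be a connected subgraph with at most $L$ edges such that $\pi_1B_0\to H$ is onto. Its preimage $A\subset\mathcal C$ is connected. Define the *height* of a vertex of $Z$ by $h(v)=d(v,A)$.

**Proposition 5.1.** *There is a positive integer $C$, depending only on $X$, with the following properties. Let $\gamma$ be an edge path in $Z$ of length $\ell$.*

1. *If $\gamma$ joins a vertex $v\in\mathcal C$ to $\eta v$, where $1\ne\eta\in H$, then $h(v)\le C(L+\ell)$.*
2. *If $\alpha$ is a path in $A$ such that $\gamma\alpha$ is a loop, then $\gamma\alpha$ bounds a finite 2-chain in $Z$ whose faces lie in at most $C(L+\ell)$ orbits of $H$.*

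*Proof.* We may assume $L+\ell\ge1$. Whenever $\gamma$ passes through a cone vertex, its two spokes correspond to vertices $a_i,b_i$ of a sheet. Join these by a path $\delta_i$ in the sheet. Replacing each such passage by the projection of $\delta_i$ gives a path $\beta$ in $\mathcal C$. In the absolute case $\beta=\gamma$.

Let $B$ be the union of $B_0$ and the image of $\beta$ in $X_H$. In (1), that image is a loop that is not null-homotopic, and we take $\mathcal L=\varnothing$. In (2), $B$ is connected, and we let $\mathcal L$ consist of the image of $\beta\alpha$. Lemma 2.2 gives $B\subset Y\to X_H$, with $Y=(\Gamma,\Lambda)$ and first Betti number $b_1(Y)\le L$.

Let $E_0$ consist of the vertices of $B_0$ and the images of the vertices of $\gamma$ that lie in $\mathcal C$. Then $|E_0|\le L+\ell+2$.

*Absolute case.* Here $E_0=V(B)$ is a boundary set, and $\tau(Y)=\chi(Y)\ge1-L$. By Proposition 4.2, $Y$ has $O(L+\ell)$ vertices. Being folded, it also has $O(L+\ell)$ faces. Statement (1) follows because $Y$ is connected. Statement (2) follows by lifting a null-homotopy in $Y$.

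*Relative case.* Let $\Theta\subset\Gamma\times Q$ be the union of the images of $\Lambda$ and of the paths $\delta_i$. Let $\Delta$ be the union of those components of $\Theta$ that contain the image of some $\delta_i$. There are at most $\ell$ of them. Let $Y_0$ be obtained from $Y$ by omitting the faces that map into $\Delta$. Then $(Y_0,\Delta)$ is a marked complex.

The set $E_0$ is a boundary set for $(Y_0,\Delta)$. Indeed, every edge of $B$ is marked or has both ends in $E_0$, and every vertex of $B$ is marked or lies in $E_0$. The omitted faces meet only marked cells. So the two required conditions follow from Lemma 2.2(2) and (3), the second by restricting $V(B)$-cycles to the remaining faces.

Attach to $Y_0$ a cone on each component of $\Delta$. The boundaries of the omitted faces become null-homotopic, so the resulting connected 2-complex has first Betti number at most $L$. Its Euler characteristic is $\tau(Y_0,\Delta)$ plus the number of cones. Therefore $\tau(Y_0,\Delta)\ge1-L-\ell$.

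Call a vertex of $\Gamma$ *special* if it is a gut vertex of $(Y_0,\Delta)$ or lies in $E_0$. By Proposition 4.2, there are $O(L+\ell)$ special vertices.

For (1), join $B_0$ to the image of $v$ by an embedded path in $\Gamma$, and cut this path at its special vertices. Consider a piece with more than one edge. Each of its edges has an endpoint outside $E_0$, so it lifts to $\Theta$. These lifts fit together, because the interior vertices of the piece are not gut vertices. Any lift of the piece to $\mathcal C$ is therefore the projection of a path in a sheet, and its endpoints are at distance at most two in $Z$. This gives $h(v)=O(L+\ell)$.

For (2), lift $Y\to X_H$ to universal covers, so that $\beta\alpha$ is the image of a loop in $\widetilde Y$. This loop bounds a finite set of faces of $\widetilde Y$. Their boundaries lift to loops in the preimage $\widetilde\Theta\subset\widetilde Y^{(1)}\times Q$ of $\Theta$. Let $\tilde c$ be the 1-chain in $\widetilde\Theta$ that is the sum of these loops and the lifts of the $\delta_i$ along $\beta$.

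When $\tilde c$ is projected to $\widetilde Y^{(1)}$, the contributions of the $\delta_i$ cancel. What remains is the lift of $\alpha$ and of the edges of $\gamma$ in $\mathcal C$. Hence each edge of $\tilde c$ either lies over one of these edges or has the same projection as another edge of $\tilde c$. In the first case its initial vertex lies over $E_0$. In the second it lies over a gut vertex, because $Q\to\Omega$ is an immersion. So the edges of $\tilde c$ have only $O(L+\ell)$ distinct images in $\Gamma\times Q$.

Push $\tilde c$ forward to a 1-chain $c$ in $\mathcal C\times Q$. Its edges lie in $O(L+\ell)$ orbits of $H$. Its boundary is $\sum_i(a_i+b_i)$, and its projection to $\mathcal C$ is the part of $\gamma\alpha$ lying in $\mathcal C$. The triangles corresponding to its edges therefore have boundary $\gamma\alpha$. ∎

Taking $H=1$ and $B_0$ a single vertex gives the following.

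> **(Iso)** Every loop of length $\ell$ in $Z$ bounds a mod 2 chain with at most $C\ell$ faces.

## 6. Hyperbolicity

For Cayley complexes, it is known that (Iso) implies hyperbolicity [KK]. We give a proof because $Z$ need not be locally finite.

Let $h$ be any integer function on the vertices of $Z$ that changes by at most one along edges. A *$t$-edge* is an edge whose endpoints have values $t$ and $t+1$. A face contains $t$-edges for at most $m$ values of $t$.

**Lemma 6.1.** *Suppose that the boundary of a finite 2-chain $c$ contains exactly two $t$-edges $e,e'$. Then $c$ contains distinct faces $f_1,\dots,f_N$ such that $e\subset f_1$, $e'\subset f_N$, and consecutive faces share a $t$-edge. In particular, the endpoints of $e$ are within $Nm$ of those of $e'$.*

*Proof.* Form the bipartite graph that joins each face of $c$ to its $t$-edges, with multiplicity. Every face has even valence. The only vertices of odd valence are $e$ and $e'$, so they lie in the same component. ∎

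**Proposition 6.2.** *The 1-skeleton of $Z$ is hyperbolic.*

*Proof.* Let $x$ be a vertex on a geodesic edge path. Suppose that the endpoints of this geodesic are joined by a path staying at distance at least $R\in\mathbb N$ from $x$. Let $\ell$ be the length of the resulting loop, and fill it using (Iso).

Apply Lemma 6.1 with $h=d(x,\cdot)$. For $0\le t<R$ the loop has exactly two $t$-edges, and their outer endpoints are $2t+2$ apart. Thus at least $(2t+2)/m$ faces of the filling contain a $t$-edge. Summing over $t$ gives
$$R^2\le Cm^2\ell. \tag{$*$}$$

Now take any asymptotic cone of $Z^{(1)}$, with scaling factors $\lambda_i\to\infty$. Join two of its points by an ultralimit $\sigma$ of geodesics. Suppose that some arc between these points misses a point of $\sigma$. Subdivide the arc finely, choose representatives of the subdivision points, and join consecutive representatives by geodesics. For almost all $i$ this gives a loop as above with $\ell=O(\lambda_i)$ and $R\ge r\lambda_i$, for a fixed $r>0$. This contradicts $(*)$.

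So every arc between the two points contains $\sigma$, and hence equals $\sigma$. Thus every asymptotic cone is an $\mathbb R$-tree. By Gromov's criterion [DK, Chapter 11], $Z^{(1)}$ is hyperbolic. ∎

In the absolute case this proves that $G$ is hyperbolic.

In the relative case we use Bowditch's definition [Bo]. A graph is *fine* if each edge lies in only finitely many embedded circuits of each length. The group $G$ is hyperbolic relative to $P$ if it acts on a connected, fine, hyperbolic graph with finite edge stabilizers and finitely many orbits of edges, and the infinite vertex stabilizers are the conjugates of $P$. Loops and repeated edges may be discarded. For $Z^{(1)}$, only fineness remains to be checked. We use the following observation.

> **(S)** Suppose that a loop bounds a finite 2-chain $c$ and passes exactly once through a given cone vertex, along spokes $a,b$. Then the edges of that sheet corresponding to triangles of $c$ contain a path from $a$ to $b$.

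Indeed, those edges form a finite 1-chain with boundary $a+b$.

By (Iso) and (S), an embedded circuit of length $\ell$ enters and leaves each cone vertex along spokes at most $C\ell$ apart in the sheet. Sheets are locally finite, and all other vertices have finite valence. So, when such a circuit is traced from a given edge, there are finitely many choices at every step. Hence $Z^{(1)}$ is fine, and $G$ is hyperbolic relative to $P$.

## 7. Quasiconvexity

Return to $H$, $A$ and the height $h$ of §5, with $L\ge1$.

**Proposition 7.1.** *There is a constant $C'$, depending only on $X$, with the following property. If $x,x'$ are adjacent vertices of $Z$ and $p,p'$ are nearest vertices to them in $A$, then $d(p,p')\le C'L$.*

*Proof.* Let $C$ be as in Proposition 5.1, and put $k=12Cm$ and $M=km$. Let $q,q'$ be geodesics from $p$ to $x$ and from $p'$ to $x'$. Then $q(t)$ and $q'(t)$ have height $t$.

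Let $R\ge0$ be the least integer with $d(q(R),q'(R))\le M$. It exists, since this distance is at most two at height $\min(h(x),h(x'))$. As $d(p,p')\le2R+M$, it suffices to show that $R=O(L)$. We may assume $R\ge L+3M$.

Let $\gamma$ follow $q$ up to height $R$, cross to $q'(R)$ by a geodesic, and descend along $q'$. Close it up by a path $\alpha$ in $A$. By Proposition 5.1(2), $\gamma\alpha$ bounds a chain $c$ whose faces lie in at most $C(L+2R+M)\le3CR$ orbits of $H$.

There are at least $R/4$ integers $t$ with $R/3\le t\le2R/3-1$. Height is $H$-invariant, and each face contains $t$-edges for at most $m$ values of $t$. So for one such $t$, the faces of $c$ containing a $t$-edge lie in at most $12Cm=k$ orbits.

The crossing geodesic stays at height at least $R-M\ge t+1$, and $\alpha$ has height zero. Since $t<R$, we have $d(q(t),q'(t))>M$. The loop therefore has exactly two $t$-edges, one on $q$ and one on $q'$. Lemma 6.1 gives distinct faces $f_1,\dots,f_N$ with $Nm>M$, that is, with $N>k$.

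Two of $f_1,\dots,f_{k+1}$ lie in the same orbit, say $f_j=\eta f_i$ with $1\ne\eta\in H$. Choose a vertex $v\in\mathcal C$ of $f_i$. Then $h(v)\ge t-m$ and $d(v,\eta v)\le(k+1)m$. Proposition 5.1(1) gives
$$R/3-m\le C\big(L+(k+1)m\big),$$
as required. ∎

Put $D=C'L$, taking $C'\geq1$.

**End of the proof of Theorem B.** Let $B_0$ be the union of the based lifts to $X_H$ of the generating loops. Take a geodesic between two vertices of $A$, and let $x$ be a vertex of greatest height $R$ on it. Let $x_1,\dots,x_N$ be its consecutive vertices within $2R$ of $x$, and let $p_i\in A$ be a nearest vertex to $x_i$.

The broken geodesic through $x_1,p_1,\dots,p_N,x_N$ has at most $4R+2$ segments. Its first and last segments stay at distance at least $R$ from $x$. Indeed, each is either a point of $A$, or has length at most $R$ and an endpoint at distance $2R$ from $x$. By Proposition 7.1, the other segments stay at distance at least $R-D$ from $x$.

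If triangles in $\mathcal C$ are $\delta$-slim, repeated bisection of this polygon gives
$$R-D\le\delta\lceil\log_2(4R+2)\rceil .$$
Hence $R=O(L)$. The graph $A$ contains the $H$-orbit of the base vertex and lies within $L$ of it. That orbit is therefore $O(L)$-quasiconvex. ∎

**End of the proof of Theorem A.** By Martínez-Pedroza and Wise [MW1], $H$ is relatively quasiconvex if $Z^{(1)}$ has a nonempty, connected, $H$-invariant, quasi-isometrically embedded subgraph with finitely many $H$-orbits of edges.

Let $A'$ be the union of $A$ and all geodesics of length at most $D$ between vertices of $A$. It is connected and $H$-invariant. Applying Proposition 7.1 along a geodesic shows that $d_{A'}(y,y')\le D\,d(y,y')$ for vertices $y,y'\in A$. Every vertex of $A'$ is within $D$ of $A$ inside $A'$. So $A'$ is quasi-isometrically embedded.

It remains to count orbits of edges. Let $\gamma$ be one of the added geodesics. Close it up in $A$, and fill the loop using Proposition 5.1(2). This loop visits each cone vertex at most once. Use (S) to replace each passage through a cone vertex by the projection of a path in the sheet.

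The result is a path in $\mathcal C$ that starts in $A$, visits every vertex of $\gamma$ lying in $\mathcal C$, and uses at most $D+C(L+D)$ orbits of edges. The images of these vertices therefore lie within $D+C(L+D)$ of $B_0$ in the locally finite graph $H\backslash\mathcal C$. This bound is independent of $\gamma$.

Every edge of $Z$ has an endpoint in $\mathcal C$, and such vertices have finite valence. Hence $A'$ has finitely many $H$-orbits of edges, and $H$ is relatively quasiconvex. ∎

## References

- [Bo] B. H. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).
- [Bu] I. Bumagin, *The conjugacy problem for relatively hyperbolic groups*, Algebr. Geom. Topol. 4 (2004).
- [Ca] D. Calegari, *Stable commutator length is rational in free groups*, J. Amer. Math. Soc. 22 (2009).
- [DK] C. Druţu and M. Kapovich, *Geometric Group Theory*, Amer. Math. Soc., 2018.
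- [GK] D. Gabai and W. H. Kazez, *Group negative curvature for 3-manifolds with genuine laminations*, Geom. Topol. 2 (1998), 65–77.
- [KK] D. Kielak and P. Kropholler, *Isoperimetric inequalities for Poincaré duality groups*, Proc. Amer. Math. Soc. 149 (2021).
- [KM] O. Kharlampovich and A. Miasnikov, *Model theory and algorithms for one-relator groups*, arXiv:2610.25305.
- [L1] M. Linton, *One-relator hierarchies*, Duke Math. J.; arXiv:2202.11324.
- [L2] M. Linton, *Hyperbolic one-relator groups*, Canad. J. Math.; arXiv:2211.04371.
- [L3] M. Linton, *The geometry of subgroups of mapping tori of free groups*, arXiv:2510.03145.
- [LW1] L. Louder and H. Wilton, *Negative immersions for one-relator groups*, Duke Math. J. 171 (2022), 547–594.
- [LW2] L. Louder and H. Wilton, *Uniform negative immersions and the coherence of one-relator groups*, Invent. Math. 236 (2024), 673–712.
- [MW1] E. Martínez-Pedroza and D. T. Wise, *Relative quasiconvexity using fine hyperbolic graphs*, Algebr. Geom. Topol. 11 (2011).
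- [MW2] E. Martínez-Pedroza and D. T. Wise, *Coherence and negative sectional curvature in complexes of groups*, arXiv:1307.7929.
- [N] B. B. Newman, *Some results on one-relator groups*, Bull. Amer. Math. Soc. 74 (1968).
- [OAI] OpenAI, *Baumslag–Solitar-free one-relator groups are hyperbolic*, preprint, 25 September 2026, as cited in [KM].
- [Os] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).
- [St] J. R. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983).
- [TS] N. Ta Shma, *Cycle counting and character expectations using alternating structures*, arXiv:2608.27593.
- [W1] H. Wilton, *Rational curvature invariants for 2-complexes*, arXiv:2210.09853.
- [W2] H. Wilton, *Essential surfaces in graph pairs*, J. Amer. Math. Soc. 31 (2018).
- [Wi] D. T. Wise, *Sectional curvature, compact cores, and local quasiconvexity*, Geom. Funct. Anal. 14 (2004).
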